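\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\JS}{\mathcal{Z}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\Pm}{\mathrm{Prim}}
\newcommand{\Gl}{\mathrm{Glimm}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Spectra of maximal abelian subalgebras]{Spectra of Maximal Abelian Subalgebras of Separable $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{46L05}
\keywords{Maximal abelian subalgebra, singular masa, simple $C^*$-algebra, Glimm space}

\begin{abstract}
We characterize, up to isomorphism, the maximal abelian subalgebras of a separable simple $C^*$-algebra among its commutative subalgebras. In
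particular, $C[0,1]$ occurs in every infinite dimensional unital such algebra, and the spectra occurring in the CAR algebra are exactly the
compact metrizable spaces without isolated points.
\end{abstract}
\maketitle

\section{Introduction and Preliminaries} \label{S:I}

Let $A$ be a $C^*$-algebra. By Zorn's lemma $A$ has maximal abelian $*$-subalgebras (masas), and each of them has the form $C_0(X)$. Which spaces
$X$ arise? For a II$_1$ factor with separable predual every masa is isomorphic to $L^{\infty}[0,1]$. For the Calkin algebra the answer depends on
set theory; see \cite{Ko} for recent results.

If $A$ is separable and simple, what is known comes from particular constructions, some of which are surveyed in \cite{Re}. The usual diagonal of
the CAR algebra has the Cantor set as its spectrum, and Blackadar \cite{Bl} found another diagonal whose spectrum is the product of a circle and
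a Cantor set. Li \cite{Li} constructed diagonals with connected spectrum in the unital stably finite classifiable algebras; for UHF algebras and
the Jiang-Su algebra $\JS$ he obtained the Menger curve. We also recall that N. C. Phillips and S. Wassermann announced masas isomorphic to
$C[0,1]$ in UHF algebras, although we have found no printed account. As far as we know, the list of all the spectra has not been determined for
any non-elementary separable simple algebra, and the constructions just mentioned depend on an inductive limit description of $A$.

The purpose of this paper is to show that there are only the obvious obstructions. If $A$ is separable, unital and primitive and $X$ has no
isolated points, then every unital embedding of $C(X)$ in $A$ is approximately unitarily equivalent to an embedding onto a masa (Theorem
\ref{T:Main}). No nuclearity or regularity is assumed, and $A$ need not have projections. It follows that the masas of an infinite dimensional
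separable simple unital algebra are, up to isomorphism, its unital commutative subalgebras without minimal projections (Theorem \ref{T:Simple},
which also covers the non-unital case). Thus every nondegenerate Peano continuum occurs in every such algebra, and we get complete lists for those
of real rank zero, for $\JS$, and for the reduced $C^*$-algebras of the free groups (Corollary \ref{C:List}). In Section \ref{S:Centre} we drop
primitivity; the Glimm space of $A$ then appears as a factor of the spectrum.

Call a masa $D\subseteq A$ singular if $x\in A$ and $xDx^*\subseteq D$ imply $x\in D$. In the unital simple case all the spectra are realized by
singular masas. This gives a $C^*$-algebraic counterpart of Popa's existence theorem \cite{Po}. For UHF algebras, subalgebras with trivial
normalizer generated by nests of projections were constructed by Power \cite{Pw}.

Our proof combines two devices with the Baire category theorem. One is the use of Kadison's transitivity theorem to produce approximately
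commuting elements of a primitive algebra, as in Farah's bicommutant theorem \cite{F}. The other is to obtain a continuous function by comparing
the coefficients of step functions on overlapping cells; this goes back to Bratteli's work on the centres of AF algebras \cite{Br}, and is used
in this form by Lazar and Somerset \cite{LS}.

We now fix the notation. A non-zero projection $e\in A$ is minimal if $eAe = \C e$. A continuum is a compact connected metrizable space; it is
nondegenerate if it has more than one point. For the rest of this section $A$ is separable and unital, $X$ is a non-empty compact metric space,
and $\varphi : C(X)\to A$ is a unital embedding, that is, an injective unital $*$-homomorphism. Let $\Orb(\varphi)$ be the point-norm closure of
$\{\Ad u\circ \varphi \mid u\in A\ \text{unitary}\}$. Its elements are the embeddings approximately unitarily equivalent to $\varphi$. By the
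Arzel\`a-Ascoli theorem,
\[
 \rho(\psi,\psi') := \sup\{\|\psi(f) - \psi'(f)\| \mid f : X\to \R\ \text{is 1-Lipschitz}\}
\]
is a complete metric on $\Orb(\varphi)$ which gives the point-norm topology. For $x\in A$ and $\psi\in \Orb(\varphi)$ set
\[
 \alpha_{\psi}(x) := \sup_f \|[x,\psi(f)]\|, \qquad \beta_{\psi}(x) := \sup_{f,g} \|[x\psi(f)x^*,\psi(g)]\|,
\]
where $f$ and $g$ run over the continuous functions from $X$ to $[-1,1]$. For fixed $x$ these are bounded lower semicontinuous functions of
$\psi$, so their points of continuity form a dense $G_{\delta}$ set. They are also continuous in $x$, uniformly with respect to $\psi$. Since $A$
is separable, it follows that
\[
 \G(\varphi) := \{\psi\in \Orb(\varphi) \mid \alpha_{(\cdot)}(x)\ \text{and}\ \beta_{(\cdot)}(x)\ \text{are continuous at $\psi$ for all}\ x\in A\}
\]
is a dense $G_{\delta}$ subset of $\Orb(\varphi)$.

Let $\psi\in \Orb(\varphi)$. We say that an irreducible representation $\pi$ of $A$ on $H$ is admissible for $\psi$ if $\pi\psi$ is injective and
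$\pi\psi(1_{\{t\}})$ has rank one for each isolated point $t$ of $X$. Fix such a $\pi$ and let $E$ be the spectral measure of $\pi\psi$. Then
$E(U)\neq 0$ for every non-empty open set $U$. For $\delta > 0$, a $\delta$-cell is a non-empty open set $U$ of diameter at most $\delta$ with
$E(\partial U) = 0$. As $H$ is separable, all but countably many of the open balls with a given centre and radius less than $\delta/2$ are
$\delta$-cells. A $\delta$-partition is a finite family $\V = \{V_i\}$ of disjoint non-empty open sets of diameter at most $\delta$ with
$\sum_i E(V_i) = 1$. Every $\delta$-cell $U_1$ belongs to a $\delta$-partition: complete it to a cover $U_1,\ldots,U_r$ of $X$ by $\delta$-cells
and take the non-empty sets among the $U_k\setminus \bigcup_{j<k} \overline{U_j}$.

Given $\V$, write $H_i := E(V_i)H$. We call a subspace $K$ of $H$ graded if $K = \oplus_i K_i$ with $K_i\subseteq H_i$ finite dimensional. Every
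finite subset of $H$ lies in a graded subspace. A projection on $H$ is called $\delta$-local if its range is graded for some $\delta$-partition.

We shall need three lemmas, in all of which $\pi$ is admissible for $\psi$.

\begin{lem} \label{L:move}
   Let $\V$ be a $\delta$-partition, $K = \oplus_i K_i$ a graded subspace, and $a,b$ commuting self-adjoint contractions in $\oplus_i B(K_i)$.
   There are $\psi'\in \Orb(\varphi)$ with $\rho(\psi,\psi')\leq \delta$ and continuous functions $f,g : X\to [-1,1]$ such that
   $\pi\psi'(f)\xi = a\xi$ and $\pi\psi'(g)\xi = b\xi$ for all $\xi\in K$.
\end{lem}

\begin{proof}
   Choose an orthonormal basis $\{\eta_{ij}\}_j$ of $K_i$ with $a\eta_{ij} = a_{ij}\eta_{ij}$ and $b\eta_{ij} = b_{ij}\eta_{ij}$. The set $V_i$
   has at least $\dim K_i$ points, for if it is finite then its points are isolated and their number is $\dim H_i$. Hence there are continuous
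   functions $f_{ij} : X\to [0,1]$ with mutually disjoint supports such that $f_{ij}$ is supported in $V_i$ and equals $1$ on some non-empty open
   set. Choose unit vectors $\zeta_{ij}$ with $\pi\psi(f_{ij})\zeta_{ij} = \zeta_{ij}$. Then $\{\zeta_{ij}\}_j$ is an orthonormal family in $H_i$.

   Let $B_i$ be the hereditary $C^*$-subalgebra of $A$ generated by $\psi(C_0(V_i))$. These subalgebras are mutually orthogonal, and the weak
   closure of $\pi(B_i)$ is $E(V_i)B(H)E(V_i)$. On the span $L_i$ of $\{\zeta_{ij},\eta_{ij}\}_j$ there is a self-adjoint operator $T_i$ with
   $\exp(\sqrt{-1}\,T_i)\zeta_{ij} = \eta_{ij}$ for all $j$. By Kadison's transitivity theorem \cite[2.7.5]{Pe} there is a self-adjoint
   $s_i\in B_i$ such that $\pi(s_i)$ agrees with $T_i$ on $L_i$. Set $u := \exp(\sqrt{-1}\sum_i s_i)$ and $\psi' := \Ad u\circ \psi$. Then
   $\pi(u)\zeta_{ij} = \eta_{ij}$, so $\pi\psi'(f_{ij})$ fixes $\eta_{ij}$ and annihilates the other basis vectors of $K$. Thus
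   $f := \sum a_{ij}f_{ij}$ and $g := \sum b_{ij}f_{ij}$ act as required.

   It remains to estimate $\rho(\psi,\psi')$. Let $p_i := \psi^{**}(1_{V_i})\in A^{**}$. These orthogonal projections commute with $u$ and with
   the range of $\psi$, and $u(1 - \sum p_i) = 1 - \sum p_i$. If $h : X\to \R$ is 1-Lipschitz then $\psi(h)p_i$ is within $\delta/2$ of a
   multiple of $p_i$. Therefore $\|[u,\psi(h)]\| = \max_i \|[up_i,\psi(h)p_i]\|\leq \delta$.
\end{proof}

\begin{lem} \label{L:glue}
   Let $T\in B(H)$ and suppose that $\|(1 - q)Tq\|\leq c$ for every $\delta$-local projection $q$. Then
   \begin{itemize}
      \item[(a)] for each $\delta$-cell $U$ there is $\mu_U\in \C$ such that $|\ip{T\xi}{\xi} - \mu_U|\leq 4c$ for all unit vectors
      $\xi\in E(U)H$;
      \item[(b)] $\dist(T,\pi\psi(C(X)))\leq 12c$.
   \end{itemize}
\end{lem}

\begin{proof}
   Fix a $\delta$-partition $\{V_i\}$ and a graded subspace $K = \oplus_i K_i$ with all $K_i\neq 0$. Let $e$ and $e_i$ be the projections onto
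   $K$ and $K_i$, and set $N := \oplus_i B(K_i)$. If $q\in N$ is a projection then
   \[
    [eTe,q] = (e - q)Tq - qT(e - q).
   \]
   The two terms have orthogonal ranges and orthogonal initial spaces, and both $q$ and $e - q$ are $\delta$-local; hence $\|[eTe,q]\|\leq c$. A
   self-adjoint contraction in $N$ is a convex combination of symmetries $2q - e$, so, taking real and imaginary parts, we get
   $\|[eTe,w]\|\leq 4c$ for every unitary $w$ of $N$. Averaging $weTew^*$ over the unitary group of $N$ gives scalars $\lambda_i$ with
   $|\lambda_i|\leq \|T\|$ and $\|eTe - \sum \lambda_ie_i\|\leq 4c$. Now let each $K_i$ run through an increasing sequence with dense union in
   $H_i$, and pass to a subsequence along which the scalars converge. Keeping the notation $\lambda_i$ for their limits, we obtain
   \begin{equation} \label{E:step}
      \Big\|T - \sum_i \lambda_iE(V_i)\Big\|\leq 4c.
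   \end{equation}
   Since every $\delta$-cell belongs to a $\delta$-partition, this proves (a).

   For (b), keep one partition together with the scalars in (\ref{E:step}). Take a finite cover $\{U_k\}$ of $X$ by $\delta$-cells and a
   partition of unity $\{h_k\}$ subordinate to it, and set $g := \sum_k \mu_{U_k}h_k$. If $V_i\cap U_k\neq \emptyset$ then there is a unit vector
   in $E(V_i\cap U_k)H$, so $|\lambda_i - \mu_{U_k}|\leq 8c$ by (\ref{E:step}) and (a). Consequently $|g - \lambda_i|\leq 8c$ on $V_i$. Thus
   $\|\pi\psi(g) - \sum \lambda_iE(V_i)\|\leq 8c$ and $\|T - \pi\psi(g)\|\leq 12c$.
\end{proof}

\begin{lem} \label{L:test}
   Let $x\in A$ and $c,\delta > 0$. The operator $T := \pi(x)$ satisfies the hypothesis of Lemma \ref{L:glue} in each of the following cases:
   \begin{itemize}
      \item[(a)] $\alpha_{\psi'}(x)\leq c$ for all $\psi'\in \Orb(\varphi)$ with $\rho(\psi,\psi')\leq \delta$;
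      \item[(b)] $X$ has no isolated points and $\beta_{\psi'}(x)\leq c^2$ for all such $\psi'$.
   \end{itemize}
\end{lem}

\begin{proof}
   Let $q$ be the projection onto a subspace graded for the $\delta$-partition $\{V_i\}$, and let $\xi\in qH$ and $\eta\in (1 - q)H$ be unit
   vectors. We have to show that $|\ip{T\xi}{\eta}|\leq c$.

   (a) Take a graded $K$ containing $qH$ and $\eta$, and apply Lemma \ref{L:move} with $a = b = q|_K$. Then $\pi\psi'(f)\xi = \xi$ and
   $\pi\psi'(f)\eta = 0$, so
   \[
    |\ip{T\xi}{\eta}| = |\ip{[T,\pi\psi'(f)]\xi}{\eta}|\leq \alpha_{\psi'}(x)\leq c.
   \]

   (b) Each $V_i$ contains infinitely many disjoint non-empty open sets, so $H_i$ is infinite dimensional. Set $\eta_i := E(V_i)\eta$ and note
   that $q\eta_i = 0$. Choose $\eta_i'\in H_i$ with $\|\eta_i'\| = \|\eta_i\|$ which is orthogonal to $\eta_i$, to $qH$ and to $TqH$. Then
   $\eta' := \sum \eta_i'$ is a unit vector and $qT^*\eta' = 0$. Take a graded $K$ containing $qH$, $\eta$, $\eta'$, $T^*\eta$ and $T^*\eta'$.
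   Let $a := q|_K$, and let $b$ be the operator on $K$ which interchanges $\eta_i$ and $\eta_i'$ for each $i$ and vanishes on the orthogonal
   complement of all these vectors. Then $b$ is a self-adjoint contraction in $\oplus_i B(K_i)$ and $ab = ba = 0$. With $\psi'$, $f$, $g$ given
   by Lemma \ref{L:move}, put $Y := T\pi\psi'(f)T^*$. Since $\pi\psi'(g)$ interchanges $\eta$ and $\eta'$,
   \[
    \ip{[Y,\pi\psi'(g)]\eta'}{\eta} = \ip{Y\eta}{\eta} - \ip{Y\eta'}{\eta'} = \|qT^*\eta\|^2 - \|qT^*\eta'\|^2\geq |\ip{T\xi}{\eta}|^2.
   \]
   Hence $|\ip{T\xi}{\eta}|^2\leq \beta_{\psi'}(x)\leq c^2$.
\end{proof}

\section{Masas of primitive algebras} \label{S:Prim}

In this section we determine which commutative subalgebras of a separable primitive $C^*$-algebra can be perturbed to masas.

\begin{thm} \label{T:Main}
   Let $A$ be a separable unital primitive $C^*$-algebra, $X$ a compact metrizable space and $\varphi : C(X)\to A$ a unital embedding. The
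   following are equivalent:
   \begin{itemize}
      \item[(i)] $\varphi$ is approximately unitarily equivalent to an embedding whose range is a masa of $A$;
      \item[(ii)] $\varphi(1_{\{t\}})$ is a minimal projection of $A$ for every isolated point $t$ of $X$;
      \item[(iii)] for every $\psi$ in the dense $G_{\delta}$ subset $\G(\varphi)$ of $\Orb(\varphi)$, the algebra $D := \psi(C(X))$ is a masa
      of $A$ and
      \begin{equation} \label{E:masa}
         \dist(x,D)\leq 12\,\alpha_{\psi}(x), \qquad x\in A.
      \end{equation}
   \end{itemize}
   If $X$ has no isolated points then these conditions hold, and the masas in (iii) are singular; in fact
   \begin{equation} \label{E:sing}
      \dist(x,D)\leq 12\,\beta_{\psi}(x)^{1/2}, \qquad x\in A.
   \end{equation}
\end{thm}

\begin{rems}
   \begin{enumerate}
      \item Separability cannot be omitted: a II$_1$ factor is simple and contains $C[0,1]$, but none of its masas is norm separable. Nor can
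      primitivity be omitted, since every masa contains the centre.
      \item The inequality (\ref{E:masa}) passes to norm ultrapowers. Thus $D^{\omega}$ is a masa of $A^{\omega}$ for every ultrafilter $\omega$.
   \end{enumerate}
\end{rems}

\begin{proof}
   Observe first that if $t$ is isolated and $\psi\in \Orb(\varphi)$ then $\psi(1_{\{t\}})$ is unitarily equivalent to $\varphi(1_{\{t\}})$,
   because projections at distance less than $1$ are unitarily equivalent.

   $(i)\Rightarrow (ii)$. Suppose that $\psi\in \Orb(\varphi)$ and that $D = \psi(C(X))$ is a masa. Let $t$ be isolated and
   $e := \psi(1_{\{t\}})$. Then $eAe$ commutes with $D$, so $eAe\subseteq eD = \C e$. Hence $\varphi(1_{\{t\}})$ is minimal too.

   $(ii)\Rightarrow (iii)$. Let $\pi$ be a faithful irreducible representation of $A$. It maps minimal projections to projections of rank one, so
   it is admissible for every $\psi\in \Orb(\varphi)$. Let $\psi\in \G(\varphi)$, $x\in A$ and $c > \alpha_{\psi}(x)$. By the continuity of
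   $\alpha_{(\cdot)}(x)$ at $\psi$, condition (a) of Lemma \ref{L:test} holds for some $\delta > 0$. Since $\pi$ is isometric, Lemma
   \ref{L:glue} gives $\dist(x,D)\leq 12c$. This proves (\ref{E:masa}). If $x$ commutes with $D$ then $\alpha_{\psi}(x) = 0$, so $x\in D$.

   $(iii)\Rightarrow (i)$. This is clear, as $\G(\varphi)$ is not empty.

   Suppose finally that $X$ has no isolated points, so that (ii) holds vacuously. If $\psi\in \G(\varphi)$ and $c > \beta_{\psi}(x)^{1/2}$, then
   condition (b) of Lemma \ref{L:test} holds for some $\delta > 0$, and again $\dist(x,D)\leq 12c$. This proves (\ref{E:sing}). If
   $xDx^*\subseteq D$ then $\beta_{\psi}(x) = 0$, so $x\in D$.
\end{proof}

\section{Spectra of masas in simple algebras} \label{S:Simple}

We now turn to the question raised in the Introduction. A simple $C^*$-algebra which has a minimal projection is elementary, that is, isomorphic
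to the algebra of compact operators on some Hilbert space. Its masas are the diagonal algebras of the orthonormal bases, and we leave this case
aside.

\begin{thm} \label{T:Simple}
   Let $A$ be a separable simple non-elementary $C^*$-algebra. The following are equivalent for a non-empty locally compact Hausdorff space $X$:
   \begin{itemize}
      \item[(i)] $C_0(X)$ is isomorphic to a masa of $A$;
      \item[(ii)] $C_0(X)$ is isomorphic to a $C^*$-subalgebra of $A$, $X$ has no isolated points, and $X$ is compact if and only if $A$ is
      unital.
   \end{itemize}
   If $A$ is unital, the masa in (i) can be chosen to be singular.
\end{thm}

\begin{proof}
   $(i)\Rightarrow (ii)$. Let $D\cong C_0(X)$ be a masa. An isolated point of $X$ would give a minimal projection of $A$, as in the preceding
   proof. If $A$ is unital then $1\in D$, so $X$ is compact. Conversely, if $D$ has a unit $e$ then $(1 - e)A(1 - e)$ annihilates $D$, so it is
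   contained in $D$ and is therefore zero. Thus $e$ is a unit for $A$.

   $(ii)\Rightarrow (i)$. The algebra $A$ is primitive, and $X$ is second countable since $A$ is separable. Let $\varphi_0 : C_0(X)\to A$ be an
   embedding. If $A$ is unital, pick $t\in X$ and apply Theorem \ref{T:Main} to the unital embedding
   $f\mapsto \varphi_0(f) + f(t)(1 - \varphi_0(1))$.

   If $A$ is not unital then its unitization $A^+$ is primitive, and the one-point compactification $X^+$ has no isolated points. Apply Theorem
   \ref{T:Main} to the unitization $\varphi : C(X^+)\to A^+$ of $\varphi_0$, obtaining $\psi\in \Orb(\varphi)$ whose range is a masa of $A^+$.
   Since $A$ is a closed ideal, $\psi(C_0(X))\subseteq A$. The commutant of $\psi(C_0(X))$ in $A$ is therefore
   $\psi(C(X^+))\cap A = \psi(C_0(X))$.
\end{proof}

To make condition (ii) explicit we use a special case of \cite[Corollary C]{CGSTW}: for $X$ compact metrizable, a morphism from the Elliott
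invariant of $C(X)$ to that of $\JS$ which sends the trace $\tau_{\JS}$ to a faithful trace is induced by a unital embedding. When $X$ is
connected, such a morphism is given by the rank on $K_0$, zero on $K_1$, and any probability measure of full support. Thus:
\begin{itemize}
   \item[$(*)$] if $X$ is a continuum and $\mu$ is a Borel probability measure on $X$ of full support, there is a unital embedding
   $\varphi : C(X)\to \JS$ with $\tau_{\JS}\circ \varphi = \mu$.
\end{itemize}
Recall that $A$ has property (SP) if each non-zero hereditary $C^*$-subalgebra of $A$ contains a non-zero projection. Algebras of real rank zero,
such as AF algebras and the Cuntz algebras, have this property.

\begin{cor} \label{C:List}
   Let $A$ be an infinite dimensional separable simple unital $C^*$-algebra. Let $\mathcal{M}(A)$ be the class of spaces homeomorphic to the
   spectrum of a masa of $A$, and $\mathcal{P}$ the class of non-empty compact metrizable spaces without isolated points.
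   \begin{itemize}
      \item[(a)] $\mathcal{M}(A)$ contains every nondegenerate Peano continuum.
      \item[(b)] If $A$ has property (SP) then $\mathcal{M}(A) = \mathcal{P}$.
      \item[(c)] If $A$ has no projections other than $0$ and $1$ and contains $\JS$ unitally, then $\mathcal{M}(A)$ is the class of
      nondegenerate continua. This applies to $\JS$ and to $C_r^*(F_n)$, $2\leq n\leq \infty$.
      \item[(d)] Suppose that $A$ is exact and $\JS$-stable, with a unique tracial state $\tau$. If $\tau(K_0(A)) = \frac{1}{n}\mathbf{Z}$ then
      $\mathcal{M}(A)$ consists of the spaces in $\mathcal{P}$ with at most $n$ components. If there is no such $n$ then
      $\mathcal{M}(A) = \mathcal{P}$.
   \end{itemize}
\end{cor}

\begin{proof}
   By Theorem \ref{T:Simple}, $\mathcal{M}(A)$ consists of those $X\in \mathcal{P}$ for which $C(X)$ embeds in $A$. We start with (b).

   (b) If $e$ is a non-zero projection then $eAe\neq \C e$, so $eAe$ contains two orthogonal non-zero positive elements. By (SP), $e$ is the sum
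   of two non-zero projections. Repeating this, we embed $C(\{0,1\}^{\mathbf{N}})$ in $A$. Every $X\in \mathcal{P}$ is a continuous image of
   $\{0,1\}^{\mathbf{N}}$, so $C(X)$ embeds too.

   (a) Some self-adjoint element of $A$ has uncountable spectrum. Indeed, otherwise the spectrum of each non-zero positive element would have a
   non-zero isolated point, so $A$ would have (SP), and the proof of (b) would produce an element with a Cantor set as its spectrum. An
   uncountable compact subset of $\R$ contains a Cantor set avoiding $0$, so functional calculus gives a positive element with spectrum $[0,1]$.
   By the Hahn-Mazurkiewicz theorem, $C(X)$ embeds in $C[0,1]$ for every Peano continuum $X$.

   (c) The spectrum of a masa must be connected, and $(*)$ provides the embeddings. The algebra $C_r^*(F_n)$ is simple \cite{Ps} and has no
   non-trivial projections \cite{PV}. It contains $C_r^*(F_{\infty})$, in which $\JS$ embeds unitally by \cite[Section 6.3]{Rb}.

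   (d) If $\tau(K_0(A))$ is dense in $\R$ then $A$ has real rank zero \cite[Corollary 7.3]{Ro}, and (b) applies. Otherwise
   $\tau(K_0(A)) = \frac{1}{n}\mathbf{Z}$ for some $n\geq 1$. Every non-zero projection then has trace at least $1/n$, so a space in
   $\mathcal{M}(A)$ has at most $n$ components. Conversely, let $X\in \mathcal{P}$ have $k\leq n$ components. For projections $p,q$ in matrix
   algebras over $A$, $\tau(p) < \tau(q)$ implies that $p$ is equivalent to a subprojection of $q$ \cite[Corollary 4.10]{Ro}. It follows that
   there is a projection of trace $1/n$, and then that $1$ is a sum of $k$ non-zero projections $e_j$. Each $e_jAe_j$ is $\JS$-stable
   \cite[Corollary 3.1]{TW}, hence contains $\JS$ unitally, and we apply $(*)$ to each component of $X$.
\end{proof}

\begin{rems}
   \begin{enumerate}
      \item The embeddings in (a) and (b) do not require a unit. Thus $C_0(\R^n)$, which embeds in $C_0((0,1])$, is isomorphic to a masa of every
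      non-unital, non-elementary, separable simple $C^*$-algebra, for every $n\geq 1$. If such an algebra has (SP), the spectra of its masas are
      exactly the second countable, locally compact, non-compact Hausdorff spaces without isolated points.
      \item Suppose that $A$ is as in Corollary \ref{C:List}, has a unique tracial state $\tau$, and contains $\JS$ unitally. Since
      $\tau\circ \psi = \tau\circ \varphi$ for $\psi\in \Orb(\varphi)$, every nondegenerate continuum $X$ with a probability measure $\mu$ of full
      support is realized by a singular masa on which $\tau$ induces $\mu$. The largest mass of an atom of $\mu$ is preserved by the automorphisms
      of $A$. Hence there are $2^{\aleph_0}$ pairwise non-conjugate singular masas with spectrum $X$.
   \end{enumerate}
\end{rems}

The same argument works if the spectrum is allowed to vary.

\begin{prop}
   Let $A$ be an infinite dimensional separable simple unital $C^*$-algebra. Then $C^*(1,h)$ is a singular masa for all $h$ in a dense
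   $G_{\delta}$ subset of the self-adjoint part $A_{sa}$ of $A$.
\end{prop}

\begin{proof}
   For rational $r$ and $\varepsilon > 0$, consider the set of $h\in A_{sa}$ whose spectrum $\sigma(h)$ either misses
   $[r - \varepsilon,r + \varepsilon]$ or has at least two points in $(r - 2\varepsilon,r + 2\varepsilon)$. It is open, as the spectrum is
   continuous on $A_{sa}$. It is also dense: if $h$ is not in this set then $\sigma(h)$ has exactly one point in the larger interval, with
   spectral projection $e$ say, and we may add to $h$ a small self-adjoint element of $eAe\setminus \C e$. Thus $\sigma(h)$ has no isolated points
   for $h$ in a dense $G_{\delta}$ set.

   Let $\psi_h : C(\sigma(h))\to A$ be the functional calculus. The suprema defining $\alpha_{\psi_h}(x)$ and $\beta_{\psi_h}(x)$ can be taken over
   continuous functions from $\R$ to $[-1,1]$, so they are lower semicontinuous in $h$. As before, there is a dense $G_{\delta}$ set of points $h$
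   at which they are continuous for all $x\in A$. Every $\psi'\in \Orb(\psi_h)$ has the form $\psi_{h'}$ with
   $\|h - h'\|\leq \rho(\psi_h,\psi')$, so $\psi_h\in \G(\psi_h)$ for such $h$. Theorem \ref{T:Main} applies on the intersection of the two sets.
\end{proof}

We do not know whether the Peano continua in Corollary \ref{C:List}(a) can be replaced by arbitrary nondegenerate continua. By Theorem
\ref{T:Simple}, this depends only on the existence of embeddings.

\section{Algebras with a centre} \label{S:Centre}

Let $A$ be a separable unital $C^*$-algebra, no longer assumed primitive. By the Dauns-Hofmann theorem \cite[4.4.8]{Pe} its centre $Z(A)$ is the
algebra of continuous functions on the primitive ideal space $\Pm(A)$, and the spectrum of $Z(A)$ is the Glimm space $\Gl(A)$. Call a unital
embedding $\varphi : C(X)\to A$ full if $\pi\varphi$ is injective for every irreducible representation $\pi$ of $A$.

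\begin{thm} \label{T:Centre}
   Let $X$ be a compact metrizable space without isolated points and $\varphi : C(X)\to A$ a full unital embedding. For every
   $\psi\in \G(\varphi)$, the commutant of $\psi(C(X))$ in $A$ is generated by $Z(A)$ and $\psi(C(X))$. It is a masa with spectrum
   $\Gl(A)\times X$.
\end{thm}

\begin{proof}
   For each irreducible $\pi$ the map $\pi\psi$ is a pointwise limit of isometries, so $\pi$ is admissible for $\psi$. Let $x\in A$ commute with
   $\psi(C(X))$, so that $\alpha_{\psi}(x) = 0$. For each $c > 0$, condition (a) of Lemma \ref{L:test} holds with some $\delta = \delta(c)$ which
   does not depend on the representation. By Lemma \ref{L:glue}(b), for every $P\in \Pm(A)$ there is a unique $g_P\in C(X)$ with
   $x - \psi(g_P)\in P$. In particular, $x$ is normal. In an irreducible representation with kernel $P$, Lemma \ref{L:glue}(a) gives
   $|g_P - \mu_U|\leq 4c$ on each $\delta$-cell $U$. Two points $s,t$ at distance less than $\delta/2$ lie in a common $\delta$-cell, so
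   $|g_P(s) - g_P(t)|\leq 8c$. Thus the family $\{g_P\}$ is uniformly equicontinuous.

   We claim that $P\mapsto g_P(t)$ is continuous for each $t\in X$. Given $P_0$ and $\varepsilon > 0$, choose an open neighbourhood $W$ of $t$ on
   which every $g_P$ has oscillation less than $\varepsilon$. Take $h\in C(X)$ supported in $W$ with $h(t) = 1$, and a continuous function $k$ on
   $\C$ which equals $1$ at $g_{P_0}(t)$ and vanishes outside the open disc of radius $\varepsilon$ about that point. The set
   $\{P \mid k(x)\psi(h)\notin P\}$ is an open neighbourhood of $P_0$. For $P$ in this set $(k\circ g_P)h\neq 0$, so
   $|g_P(s) - g_{P_0}(t)| < \varepsilon$ for some $s\in W$. Hence $|g_P(t) - g_{P_0}(t)| < 2\varepsilon$, and the claim follows.

   Let $z_t\in Z(A)$ correspond to the function $P\mapsto g_P(t)$. If $\{h_j\}$ is a finite partition of unity on $X$ and $t_j$ lies in the
   support of $h_j$, then
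   \[
    \Big\|x - \sum_j z_{t_j}\psi(h_j)\Big\| = \sup_P \Big\|g_P - \sum_j g_P(t_j)h_j\Big\|.
   \]
   By equicontinuity this tends to $0$ with the diameters of the supports. Hence the commutant of $\psi(C(X))$ is the commutative algebra
   generated by $Z(A)$ and $\psi(C(X))$, which is therefore a masa. Finally, each character of $Z(A)$ is given by an irreducible representation
   $\pi$ of $A$, and $\pi\psi$ is injective. So the multiplication map from $Z(A)\otimes C(X) = C(\Gl(A)\times X)$ onto this masa is injective.
\end{proof}

An embedding which factors through a simple unital subalgebra of $A$ is full. By $(*)$, therefore, every separable unital $\JS$-stable
$C^*$-algebra $A$ has a masa with spectrum $\Gl(A)\times X$ for each nondegenerate continuum $X$. If $A$ contains an infinite dimensional UHF
algebra unitally, then $X$ can be any space in $\mathcal{P}$.

\end{document}
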